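\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Gal}{\operatorname{Gal}}

\begin{document}

\title[Torsion of abelian varieties over $\Q^{ab}$]{Torsion of Simple Abelian Varieties over the Maximal Abelian Extension of $\Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

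\begin{abstract}
We show that every nontrivial finite abelian group $G$ is isomorphic to $A(\Q^{ab})_{\tors}$ for infinitely many geometrically simple abelian varieties $A/\Q$ of dimension $O((\log \#G)^{48})$. In particular, no polynomial in $\dim A$ bounds the primes dividing $\#A(\Q^{ab})_{\tors}$. The varieties come from curves on the square of a modular curve with prescribed contact at pairs of cusps.
\end{abstract}

\maketitle

\section{Introduction and Notation}

Let $A$ be an abelian variety over $\Q$. Ribet \cite{ribet} proved that $A$ has only finitely many torsion points over the maximal abelian extension $\Q^{ab}$. Write $\Phi_g(\Q^{ab})$ for the set of isomorphism classes of the groups $A(\Q^{ab})_{\tors}$ with $\dim A=g$. This set is known only for $g=1$.

\begin{theorem}[Chou \cite{chou}]\label{chou}
The set $\Phi_1(\Q^{ab})$ is an explicit finite list. It contains the trivial group, and its largest member is $\Z/163\Z$.
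\end{theorem}

For $g\ge2$ even the rational torsion is not known to be bounded (see \cite{poonen}), and work has concentrated on constructing examples. Flynn \cite{flynn} conjectured that every integer up to a constant times $g$ is the order of a rational point on a hyperelliptic Jacobian of dimension $g$. Lepr\'evost \cite{leprevost} proved this for all orders up to $3g$. Particular orders that are quadratic in $g$ have also been realized; see Suluyer and Sadek \cite{ss} and the references there. The cuspidal groups of modular Jacobians are much larger \cite{kl}, but their orders are products of generalized Bernoulli numbers, whose prime factors cannot be prescribed.

We show that the whole group $A(\Q^{ab})_{\tors}$ can be prescribed, in a dimension that is polynomial in the number of digits of its order.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. For every nontrivial finite abelian group $G$ there are infinitely many abelian varieties $A/\Q$, pairwise non-isomorphic over $\overline\Q$, such that
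\[
A(\Q^{ab})_{\tors}=A(\Q)_{\tors}\cong G,\qquad
\operatorname{End}(A_{\overline\Q})=\Z,\qquad
\dim A\le C(\log\#G)^{48}.
\]
\end{theorem}

Multiplying $A$ by a power of an elliptic curve with trivial torsion over $\Q^{ab}$, which exists by Theorem \ref{chou}, gives a statement in every dimension.

\begin{corollary}
There is a constant $c>0$ such that, for every $g\geq1$, the set $\Phi_g(\Q^{ab})$ contains all abelian groups of order at most $\exp(cg^{1/48})$.
\end{corollary}

This falls short of an analogue of Theorem \ref{chou}: we prove no upper bound, and the finiteness of $\Phi_g(\Q^{ab})$ for $g\ge2$ remains open. We have not optimized the exponent $48$.

One step, Lemma \ref{products}, uses the recent theorem that Dirichlet $L$-functions have no zeros with real part greater than $7/8$ (\cite{qrh}; see also \cite{liu}). Without that theorem, our proof still gives Theorem \ref{main} for $G=\Z/\ell\Z$ for all but $O(X^{3/5})$ of the primes $\ell\le X$.

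The model for the construction is classical: the vertices of a closed polygon of tangent lines to a plane cubic are torsion points. Curves of high contact are used to produce torsion divisors in \cite{abst,djz,km}. A long polygon presents a difficulty in higher degree, because every crossing of two non-adjacent sides imposes a multiplicative condition. We replace the plane by $X(p)\times X(p)$ and the sides by fibres over cusps. Modular units then make all of these conditions hold automatically. Our use of the Hodge index theorem is of the kind found in \cite{nori}, and the monodromy argument for simplicity is the usual one for hyperplane sections (compare \cite{cvdg}).

Section \ref{sec:units} supplies the modular units and Section \ref{sec:curves} constructs the curves. Section \ref{sec:torsion} finds an explicit torsion subgroup in a quotient of their Jacobians. Section \ref{sec:eliminate} shows that, for most of the curves, there is no other torsion over $\Q^{ab}$. Section \ref{sec:dimension} chooses the parameters and proves Theorem \ref{main}, and Section \ref{sec:example} gives an example.

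Throughout, $\equiv$ between divisors denotes numerical equivalence. Points, components, Picard groups and N\'eron--Severi groups are geometric unless a field is named. Implied constants are absolute.

\section{Modular Units}\label{sec:units}

Fix a prime $p\ge 11$ congruent to $3$ modulo $4$ and a positive integer $k\le (p-3)/2$. Put
\[
d=p-1,\qquad e=p(p^2-1).
\]

\begin{lemma}\label{units}
There is a smooth, projective, geometrically connected curve $B/\Q$ of genus $\gamma<p^3/24$ that carries
\begin{enumerate}
\item pairwise disjoint reduced effective $\Q$-rational divisors $P_0,\dots,P_k$, each of degree $d$;
\item functions $u_1,\dots,u_k\in\Q(B)$ such that $\operatorname{div}u_i=e(P_i-P_0)$, and $u_i=1$ at every point of $P_j$ for $j\ne0,i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the field of modular functions of level $p$ with Fourier coefficients in $\Q(\zeta_p)$. It is Galois over $\Q(j)$ with group $\operatorname{GL}_2(\F_p)/\pm1$, which acts on $\zeta_p$ through the determinant. This group permutes the functions
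\[
h_\infty=p^{12}\frac{\Delta(p\tau)}{\Delta(\tau)},\qquad
h_s=\frac{\Delta((\tau+s)/p)}{\Delta(\tau)}\quad(s\in\F_p)
\]
as it permutes $\mathbb P^1(\F_p)$; see \cite[Chapters 6, 11 and 12]{lang}. They have no zeros or poles away from the cusps.

In the local parameter $q=\exp(2\pi i\tau/p)$ at the infinite cusp of $X(p)$, the function $h_\infty$ has order $p^2-p$, and $h_s$ has leading term $\zeta_p^{s}q^{1-p}$. The group $\operatorname{SL}_2(\F_p)$ is transitive on the $(p^2-1)/2$ cusps. So at each cusp exactly one of the functions has order $p^2-p$. The others have order $1-p$, and their ratios take values that are $p$-th roots of unity. Let $K_s$ be the sum of the $(p-1)/2$ cusps at which $h_s$ vanishes.

Let $H$ be generated by the scalar matrices and $\operatorname{diag}(1,-1)$. Since $-1$ is not a square modulo $p$, the determinant is surjective on $H$, with kernel $\pm1$. The fixed field of $H$ is therefore the function field of a model $B$ of $X(p)$ over $\Q$. Its genus is $1+(p^2-1)(p-6)/24$. The group $H$ acts on the indices through $s\mapsto -s$, so we may take
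\[
P_i=K_{i+1}+K_{-i-1},\qquad u_i=\left(\frac{h_{i+1}h_{-i-1}}{h_1h_{-1}}\right)^{p}.\qedhere
\]
\end{proof}

\section{Curves with Prescribed Contact}\label{sec:curves}

\begin{defn}\label{pattern}
A \emph{pattern} of degree $n$ consists of a map $\sigma$ from $\{1,\dots,k\}$ to itself and pairs of coprime positive integers $(a_i,b_i)$ such that, for every $i$,
\[
\sigma(\sigma(i))\ne i,\qquad b_i\ge p^2\max_j a_j,\qquad b_i+\sum_{\sigma(j)=i}a_j=n.
\]
\end{defn}

Fix a pattern. On $S=B\times B$ put $R_i=P_i\times B$ and $C_i=B\times P_i$, and let
\[
D=\sum_{i=1}^k(R_i+C_i),\qquad \cM=\cO_S\bigl(en(R_0+C_0)\bigr).
\]
We call the components of the $R_i$ \emph{rows} and those of the $C_i$ \emph{columns}, for $i\geq 1$.

A node of $D$ is \emph{marked} if it lies in $R_i\cap C_{\sigma(i)}$ or in $C_i\cap R_{\sigma(i)}$ for some $i$. At such a node, the component with index $i$ is \emph{major} and the one with index $\sigma(i)$ is \emph{minor}. We write $x$ and $y$ for local equations of the major and minor components, and $(a,b)$ for $(a_i,b_i)$. Let $v$ be the monomial valuation with
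\[
v(x)=b,\qquad v(y)=a.
\]
Let $\cI$ be the ideal sheaf defined by $v\ge eab$ at every marked node, and let $\cJ$ be the one defined by $v\ge eab+2$. Both are defined over $\Q$. For $t\geq1$ put
\[
\cF_t=\cM\otimes\bigl(\cJ\cap\cO_S(-tD)\bigr),
\]
and let $t_0=e\max_j a_j$.

\begin{lemma}\label{vanishing}
We have $\cF_{t_0}=\mathcal L\boxtimes\mathcal L$ for a line bundle $\mathcal L$ on $B$ of degree at least $2\gamma+4$. Moreover $H^1(S,\cF_1)=0$.
\end{lemma}

\begin{proof}
Our bounds on $k$ and $\gamma$ give $d(p^2-2k)\ge2\gamma+4$. Since $t_0(a+b)\ge eab+2$, we have $\cF_{t_0}=\cM(-t_0D)$. This equals $\mathcal L\boxtimes\mathcal L$ with
\[
\deg\mathcal L=d(en-t_0k)\ge d(p^2-k).
\]
That proves the first claim, and the K\"unneth formula gives $H^1(\cF_{t_0})=0$. It remains to show that $H^1(\cF_t/\cF_{t+1})=0$ for $1\le t<t_0$.

The quotient $\cF_t/\cF_{t+1}$ is a subsheaf of $\cM(-tD)|_D$. Let $Z$ be a component of $R_i$ or $C_i$. Let $\mathcal N_Z\subset\cM(-tD)|_Z$ be the line bundle of sections that vanish to order at least
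\begin{itemize}
\item $eb_i-tp^2+1$ at the $d$ marked nodes where $Z$ is major;
\item $ea_j$ at the $d$ marked nodes where $Z$ meets a component of index $j$, for each $j$ with $\sigma(j)=i$;
\item $1$ at the remaining nodes on $Z$, of which there are at most $d(k-1)$.
\end{itemize}
All these orders are positive. Since $b\ge ap^2$, both $(xy)^ty^{eb-tp^2+1}$ and $(xy)^tx^{ea}$ have valuation at least $eab+2$. Hence $\cF_t/\cF_{t+1}$ contains $\bigoplus_Z\mathcal N_Z$, with a quotient of finite length. By the last condition of Definition \ref{pattern},
\begin{align*}
\deg\mathcal N_Z&\ge d\Bigl(en-tk-(eb_i-tp^2+1)-\sum_{\sigma(j)=i}ea_j-(k-1)\Bigr)\\
&=d(tp^2-tk-k)\ \ge\ d(p^2-2k).
\end{align*}
As $Z\cong B$, it follows that $H^1(\mathcal N_Z)=0$.
\end{proof}

We next define a section $f$ of $\cM|_D$. On each component of $R_i$ and $C_i$, identified with $B$, let $f$ be the function
\[
f_i=u_{\sigma(i)}^{\,b_i}\prod_{\sigma(j)=i}u_j^{\,a_j},
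\]
whose polar divisor is $enP_0$. At a marked node both branches give the value $0$. At any other node both give the value $1$, by Lemma \ref{units}. So the $f_i$ glue.

At a marked node, $f$ is a unit times $y^{eb}$ on the major component and a unit times $x^{ea}$ on the minor one. Thus $f$ lifts locally to $\cM\otimes\cI$. The sheaf $\cM\otimes(\cI\cap\cO_S(-D))$ contains $\cF_1$ with a quotient of finite length, so its $H^1$ vanishes. Therefore
\[
\A=\{F\in H^0(S,\cM\otimes\cI):F|_D=f\}
\]
is nonempty. It is an affine space over $\Q$ under the vector space
\[
\Lambda=H^0\bigl(S,\cM\otimes(\cI\cap\cO_S(-D))\bigr).
\]

Above each marked node, blow up nodes of the total transform of $D$, following Euclid's algorithm for $(a,b)$, until $v$ is the order of vanishing along an exceptional curve $E$. This gives a morphism $\pi\colon\widetilde S\to S$ of smooth surfaces over $\Q$. Let $\widetilde D$ be the union of all components of $\pi^{-1}(D)$ other than the curves $E$, and put
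\[
U=\widetilde S\setminus\widetilde D.
\]
Then $U$ is the disjoint union of $S\setminus D$ and the curves $E\cap U$. Each $E\cap U$ is a copy of $\mathbb G_m$ with coordinate $z=x^a/y^b$.

\begin{proposition}\label{curves}
The sheaf $\mathcal H=\pi^*\cM\otimes\cI\cO_{\widetilde S}$ is invertible. For $F\in\A$, let $Y_F\subset\widetilde S$ be the divisor of $F$ as a section of $\mathcal H$.
\begin{enumerate}
\item The projective curve $Y_F$ is contained in $U$.
\item The sections in $\Lambda$ generate the $1$-jets of $\mathcal H$ at every point of $U$.
\item The $F$ for which $Y_F$ is singular form an irreducible hypersurface in $\A$. For a general such $F$, the only singularity is one node.
\item If $Y_F$ is smooth, then it is connected, $Y_F^2>0$, and its genus is at most $2p^8n^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Near a marked node, the components of $\pi^{-1}(D)$ form a chain, and each corresponds to a monomial valuation. On the major side of $E$, the monomial $y^{eb}$ divides every other monomial in $\cI$, and the quotient vanishes on every exceptional curve on that side. The same holds for $x^{ea}$ on the minor side. Hence $\mathcal H$ is invertible. Both monomials occur in $F$ with nonzero coefficients, and $f$ has no zeros away from the marked nodes. So $F$ generates $\mathcal H$ along $\widetilde D$, which proves (1).

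On $S\setminus D$, statement (2) follows from the first claim of Lemma \ref{vanishing}. By the second claim, every monomial in $\cI$ that is divisible by $xy$ agrees modulo $\cJ$ with an element of $\Lambda$. Sections of $\cM\otimes\cJ$ vanish to order at least $2$ along $E$ as sections of $\mathcal H$. After division by $y^{eb}$, the monomials $x^ay^{(e-1)b}$ and $x^{2a}y^{(e-2)b}$ become $z$ and $z^2$. Since $a$ and $b$ are coprime, there is also a monomial of valuation $eab+1$ divisible by $xy$, and it becomes a local equation of $E$. These three functions generate the $1$-jets along $E\cap U$.

By (2), the pairs $(F,w)$ with $Y_F$ singular at $w$ form an affine bundle over $U$. It is irreducible of dimension $\dim\A-1$. At a point $w\in S\setminus D$ we can prescribe the $2$-jet of $F$ independently of its $1$-jet at any other point $w'\in U$. For $w'\in S\setminus D$ this holds because $\deg\mathcal L\geq2\gamma+4$. For $w'\in E$ it holds because the sections of $\cF_{t_0}$ have zero $1$-jet at $w'$. A dimension count now gives (3).

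By Bertini's theorem the general $Y_F$ is irreducible, so every smooth $Y_F$ is connected. By (2), $Y_F^2=\deg\mathcal H|_{Y_F}$ is positive. Finally, a smooth $Y_F$ is the normalization of a curve in $|\cM|$, whose arithmetic genus is
\[
1+(den)^2+den(2\gamma-2)\le2(den)^2\le 2p^8n^2.\qedhere
\]
\end{proof}

\section{Constructing Torsion}\label{sec:torsion}

Let $\A^\circ\subset\A$ be the open set where $Y_F$ is smooth. For $F\in\A^\circ$ put
\[
A_F=\operatorname{coker}\bigl(\Pic^0(S)\to\Pic^0(Y_F)\bigr).
\]
Let $T\subset A_F$ be the image of $\Pic(U)_{\tors}$. In this section we compute $T$.

\begin{lemma}\label{hodge}
The components of $\widetilde D$ are numerically independent. For $F\in\A^\circ$, the restriction map $\Pic(U)_{\tors}\to\Pic(Y_F)$ is injective.
\end{lemma}

\begin{proof}
Suppose $Z_1\equiv Z_2$, where $Z_1$ and $Z_2$ are effective, are supported on $\widetilde D$, and have no common component. Then $Z_1^2\ge0$ and $Z_1\cdot Y_F=0$. Since $Y_F^2>0$, the Hodge index theorem gives $Z_1\equiv0$. Hence $Z_1=Z_2=0$.

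A line bundle of exact order $r$ on $U$ defines a connected \'etale cover of $U$ of degree $r$. If the bundle is trivial on $Y_F$, this cover contains $r$ disjoint copies of $Y_F$. Each has positive self-intersection in a smooth projective compactification of the cover. The Hodge index theorem forces $r=1$.
\end{proof}

Let $\mathcal T$ be the group of functions $c$ from the set of components of $D$ to $\Q/\Z$ such that
\begin{equation}\label{sums}
\sum_{Z\text{ a row}}c(Z)=\sum_{Z\text{ a column}}c(Z)=0
\end{equation}
and, at every marked node,
\begin{equation}\label{edges}
b\,c(\text{major})+a\,c(\text{minor})=0.
\end{equation}
The group $\Gal(\overline\Q/\Q)$ acts on $\mathcal T$ by permuting the components.

\begin{proposition}\label{torsion}
The group $T$ is finite and isomorphic to $\mathcal T$. If $F\in\A^\circ(\Q)$, the isomorphism is Galois equivariant.
\end{proposition}

\begin{proof}
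Let $Q$ be the cokernel of $\Pic^0(S)\to\Pic(U)$. It is the quotient of the lattice $\NS(\widetilde S)$ by the components of $\widetilde D$, so $Q_{\tors}$ is finite.

Since $\Pic^0(S)$ is divisible, every element of $Q_{\tors}$ is represented by a torsion line bundle on $U$. Thus $Q_{\tors}$ maps onto $T$. Suppose such a bundle agrees on $Y_F$ with an element of $\Pic^0(S)$. That element may be taken to be torsion, because a surjection of abelian varieties is surjective on torsion. By Lemma \ref{hodge} the two bundles agree on $U$. Hence $Q_{\tors}\cong T$.

Given $c\in\mathcal T$, use \eqref{sums} to lift it to a numerically trivial $\Q$-divisor $\Theta$ supported on $D$. Write $\pi^*\Theta=V+Z$, with $V$ supported on the curves $E$ and $Z$ supported on $\widetilde D$. By \eqref{edges}, $V$ is integral, and its class in $Q$ is torsion because $V\equiv-Z$. By Lemma \ref{hodge} this class is zero exactly when $Z$ is integral, that is, when $\Theta$ is integral. We obtain a well-defined equivariant injection $\mathcal T\to Q_{\tors}$.

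For surjectivity, let $\xi\in\NS(\widetilde S)$ have torsion image in $Q$. A multiple of $\pi_*\xi$ lies in the span of a row and a column. That span is a direct summand of $\NS(B\times B)$, so it contains $\pi_*\xi$. Hence $\xi$ is represented by an integral divisor supported on $\pi^{-1}(D)$. Its image in $Q$ is then represented by an integral combination $V$ of the curves $E$. Choose a $\Q$-divisor $Z$ on $\widetilde D$ with $V+Z\equiv0$. Then $V+Z=\pi^*\pi_*Z$, and the coefficients of $\pi_*Z$ define the required $c$.
\end{proof}

\begin{corollary}\label{rational}
Let $F\in\A^\circ(\Q)$ and let $\ell$ be a prime that divides no $b_i$. Then every point of $T$ of $\ell$-power order is rational.
\end{corollary}

\begin{proof}
If $c\in\mathcal T$ has $\ell$-power order, then \eqref{edges} shows that $c$ is constant on the components of each $R_i$ and each $C_i$. These divisors are defined over $\Q$.
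\end{proof}

\section{Eliminating Other Torsion}\label{sec:eliminate}

Fix a complex point $F$ of $\A^\circ$ and write $Y=Y_F$. By Proposition \ref{curves}(3) and Picard--Lefschetz theory \cite{lamotke}, the monodromy group on $H_1(Y,\Z)$ is generated by the transvections
\[
\tau_\delta(\xi)=\xi+\langle\xi,\delta\rangle\delta.
\]
Here $\langle\ ,\ \rangle$ is the intersection form, with a suitable sign, and $\delta$ runs over the vanishing cycles. Up to sign, these form a single orbit under monodromy.

We identify $\Pic^0(Y)_{\tors}$ with $H^1(Y,\Q/\Z)$ and with $H_1(Y,\Q/\Z)$. A vanishing cycle is homologous to zero in $U$. So $\langle\,\cdot\,,\delta\rangle$ descends to a homomorphism $(A_F)_{\tors}\to\Q/\Z$ that vanishes on $T$.

\begin{lemma}\label{cycles}
\begin{enumerate}
\item For each vanishing cycle $\delta$ there is a vanishing cycle $\delta'$ with $\langle\delta,\delta'\rangle=1$.
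\item If $\xi\in(A_F)_{\tors}$ and $\langle\xi,\delta\rangle=0$ for all $\delta$, then $\xi\in T$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sections of $\mathcal L\boxtimes\mathcal L$ generate $3$-jets. So some member of our family has an ordinary cusp at a point of $S\setminus D$, and the family unfolds this cusp versally. The two vanishing cycles of a cusp have intersection number $\pm1$. Since all vanishing cycles are conjugate up to sign, (1) follows.

For (2), let $\mathcal Y\subset\A\times U$ be the total space of the family, and let $\phi\colon\mathcal Y\to\A$ be the projection, which is proper. By Proposition \ref{curves}(2), $\mathcal Y$ is an affine bundle over $U$. Remove from $\A$ a closed subset of codimension at least $2$, so that the remaining fibres have at most one node. Call the result $\A'$, and put $\mathcal Y'=\phi^{-1}(\A')$. Then
\[
H^1(\mathcal Y',\Q/\Z)=H^1(U,\Q/\Z),\qquad H^2(\A',\Q/\Z)=0.
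\]
Lift $\xi$ to $H^1(Y,\Q/\Z)$. The lift kills all vanishing cycles, so it is monodromy invariant and extends across the nodal fibres to a section of $R^1\phi_*(\Q/\Z)$ over $\A'$. The fibres are connected, so the Leray spectral sequence shows that this section comes from $H^1(U,\Q/\Z)$. Therefore $\xi$ comes from a torsion line bundle on $U$.
\end{proof}

\begin{lemma}\label{commutators}
Let $m\geq1$.
\begin{enumerate}
\item If $\xi\in(A_F)_{\tors}$ is fixed modulo $T$ by all commutators $[\tau_\delta^m,\tau_{\delta'}^m]$, then $m^4\xi\in T$.
\item An endomorphism of $H_1(A_F,\Q)$ that commutes with all $\tau_\delta^m$ is a scalar.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\delta,\delta'$ with $\langle\delta,\delta'\rangle=1$. The maps $\tau_\delta^m$ and $\tau_{\delta'}^m$ transform the vector $(\langle\xi,\delta\rangle,\langle\xi,\delta'\rangle)$ by the matrices
\[
\begin{pmatrix}1&0\\ m&1\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}1&-m\\0&1\end{pmatrix}.
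\]
Their commutator $W$ has trace $2+m^4$, so $\det(W-1)=-m^4$. In the situation of (1), $W$ fixes the vector, and so $m^4\langle\xi,\delta\rangle=0$. By Lemma \ref{cycles}, this holds for every $\delta$, and $m^4\xi\in T$.

Since $T$ is finite, Lemma \ref{cycles}(2) shows that the forms $\langle\,\cdot\,,\delta\rangle$ have trivial common kernel on $H_1(A_F,\Q)$. So the vanishing cycles span the orthogonal complement of the image of $H_1(\Pic^0(S),\Q)$. This complement maps isomorphically onto $H_1(A_F,\Q)$.

An endomorphism $\alpha$ as in (2) satisfies $\langle\xi,\delta\rangle\alpha\delta=\langle\alpha\xi,\delta\rangle\delta$ for all $\xi$. It follows that $\alpha\delta=\lambda_\delta\delta$ for some $\lambda_\delta$, and that $\lambda_\delta=\lambda_{\delta'}$ whenever $\langle\delta,\delta'\rangle\ne0$. Now $\tau_\delta\delta'$ either equals $\delta'$ or, like $\delta'$, pairs nontrivially with $\delta$. Hence $\lambda$ is constant on the monodromy orbit, and $\alpha$ is a scalar.
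\end{proof}

To pass from monodromy to individual fibres over $\Q$, we use the following theorem.

\begin{theorem}[Zywina \cite{zywina}, Theorem 1.1]\label{zywina}
Let $\mathcal A$ be an abelian scheme over a nonempty open subvariety $X$ of a projective space over $\Q$, and let $\rho$ be the representation of $\pi_1(X)$ on its torsion points. There is a constant $C_0$ such that, for a set of $F\in X(\Q)$ of density one, the image of $\Gal(\overline\Q/\Q)$ acting on the torsion of the fibre at $F$ has index at most $C_0$ in $\rho(\pi_1(X))$.
\end{theorem}

\begin{proposition}\label{exact}
For all $F$ in a subset of $\A^\circ(\Q)$ of density one, and for every Galois-stable subgroup $T'\subseteq T$, the abelian variety $A=A_F/T'$ satisfies
\[
\operatorname{End}(A_{\overline\Q})=\Z\qquad\text{and}\qquad A(\Q^{ab})_{\tors}\subseteq T/T'.
\]
\end{proposition}

\begin{proof}
Apply Theorem \ref{zywina} to the family $A_F$. Put $m=C_0!$ and $M=m^4\,\#T$. Thin sets have density zero. So by Hilbert's irreducibility theorem we may also assume that the Galois image on $A_F[M]$ is the whole image of the fundamental group.

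The Galois image on $(A_F)_{\tors}$ contains every $\tau_\delta^m$. A geometric endomorphism of $A_F$ commutes with a subgroup of finite index in this image, and hence with a fixed power of every $\tau_\delta$. By Lemma \ref{commutators}(2) it is a scalar. Also $A_F\neq0$, by Lemma \ref{cycles}(1). This proves the first assertion.

Now let $\xi\in(A_F)_{\tors}$ map to a point of $A(\Q^{ab})$. Then every commutator in the Galois group fixes $\xi$ modulo $T$. Lemma \ref{commutators}(1) gives $m^4\xi\in T$, so $\xi\in A_F[M]$. On $A_F[M]$ the Galois image contains every $\tau_\delta$ itself. A second application of Lemma \ref{commutators}(1), with $m=1$, gives $\xi\in T$.
\end{proof}

\section{Bounding the Dimension}\label{sec:dimension}

It remains to find a small pattern for which $\mathcal T$ contains a given group. We need the following standard consequence of a zero-free region.

\begin{lemma}\label{products}
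Let $N$ be sufficiently large and put $w=(\log N)^{17}$. Suppose that no nonprincipal Dirichlet $L$-function modulo $N$ vanishes in the region $\operatorname{Re}s>7/8$, $|\operatorname{Im}s|\le w$. Let $N'$ divide $N$, and let $m>\log_2N'$ be an integer. Then every unit modulo $N'$ is a product of exactly $m$ positive integers, each at most $w$ and prime to $N$.
\end{lemma}

\begin{proof}
For a character $\chi$ modulo $N$, let $\psi(\chi)$ be the sum of $\chi(a)$ over $a\le w$, weighted by the von Mangoldt function. For the principal character $\chi_0$, the prime number theorem gives $\psi(\chi_0)\sim w$. For the other characters, the explicit formula \cite[Chapter 19]{davenport} gives
\[
\psi(\chi)\ll w^{7/8}\log^2(Nw)=o(w).
\]
We may therefore assume that $|\psi(\chi)|\le\psi(\chi_0)/2$. By orthogonality of the characters modulo $N'$, the weighted number of representations of a given unit is at least $\psi(\chi_0)^m(1-N'2^{-m})/\varphi(N')$, which is positive.
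\end{proof}

By \cite[Theorem 1.1]{qrh}, the hypothesis of the lemma holds for every $N$. Independently of that result, Montgomery's density estimate \cite[Theorem 12.2]{montgomery} bounds the number of zeros with $\operatorname{Re}s\geq7/8$ and $|\operatorname{Im}s|\le w$, summed over all primitive characters of conductor at most $X$, by $O((X^2w)^{2/7}\log^{14}(Xw))$. So the hypothesis can fail for only $O(X^{3/5})$ primes $N\le X$, as claimed in the introduction.

\begin{proof}[Proof of Theorem \ref{main}]
Write $G=\bigoplus_{t=1}^r\Z/N_t\Z$ with every $N_t\ge2$. Let $N=\#G$. If this is below the absolute constant needed in what follows, replace $N$ by a sufficiently large bounded multiple of it. Put
\[
w=(\log N)^{17},\qquad m_t=\lceil\log_2N_t\rceil+2,\qquad k=2\sum_t m_t\le8\log_2N.
\]
Choose a prime $p\geq 2k+3$, congruent to $3$ modulo $4$, with $p\ll\log N$.

Let $X=p^2w\log N$. The interval $[X,2X]$ contains $\gg X/\log X$ primes that do not divide $N$. Cut it into $p^2$ intervals of equal length. One of them contains more than $w+2$ of these primes. Let $b$ be the smallest and $n$ the largest of them. Then
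\begin{equation}\label{sizes}
w<n-b\le b/p^2,\qquad n\ll(\log N)^{20}.
\end{equation}

The pattern has one block for each $t$. A block consists of indices $i\in\Z/m_t\Z$, together with a companion index $i'$ for each $i$. By Lemma \ref{products} there are positive integers $a_i\le w$, prime to $N$, such that $\prod_ia_i$ is congruent to $(-b)^{m_t}$ modulo $N_t$. Define
\[
\sigma(i)=\sigma(i')=i+1,\qquad b_i=b,\qquad b_{i'}=n,\qquad a_{i'}=n-b-a_i.
\]
Since $m_t\ge3$, and $b$ and $n$ are primes satisfying \eqref{sizes}, this is a pattern of degree $n$.

By the choice of the $a_i$, the equations
\[
b\,c_i+a_ic_{i+1}=0,\qquad n\,c_{i'}+a_{i'}c_{i+1}=0
\]
have a solution in $N_t^{-1}\Z/\Z$ with $c_0=1/N_t$. Adding all the equations gives $n\sum_i(c_i+c_{i'})=0$. As $n$ is prime to $N_t$, the sum itself is zero. Give each row and each column whose index $j$ lies in the block the value $c_j$, and give all other components the value $0$. This function satisfies \eqref{sums} and \eqref{edges} and has order $N_t$. The functions from different blocks have disjoint supports. Hence $\mathcal T$ contains a copy of $G$.

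Take $F$ as in Proposition \ref{exact}. Write $T=T_1\times T_2$, where $T_1$ is the product of the Sylow subgroups for the primes dividing $N$. By Proposition \ref{torsion} and Corollary \ref{rational}, $T_1$ consists of rational points and contains a copy of $G$. Every subgroup of a finite abelian group is isomorphic to a quotient of it. So there is a subgroup $T_0\subseteq T_1$ with $T_1/T_0\cong G$. Put
\[
A=A_F/(T_0\times T_2).
\]
Proposition \ref{exact} gives $\operatorname{End}(A_{\overline\Q})=\Z$ and $A(\Q^{ab})_{\tors}=A(\Q)_{\tors}\cong G$. By Proposition \ref{curves}(4) and \eqref{sizes},
\[
\dim A\le2p^8n^2\ll(\log N)^{48}.
\]

Finally, choose $T_0$ inside $\mathcal T$, independently of $F$. The varieties $A$ then form a polarizable family with infinite monodromy, so the map to the moduli space is not constant. Its fibres have density zero, and we obtain infinitely many polarized isomorphism classes over $\overline\Q$. When $\operatorname{End}(A_{\overline\Q})=\Z$ there is at most one polarization of each degree. So the underlying abelian varieties also fall into infinitely many classes.
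\end{proof}

\section{An Example}\label{sec:example}

The simplest pattern is a single cycle, and it needs no analytic input. Let $p\geq 11$ be a prime congruent to $3$ modulo $4$, let $3\le k\le(p-3)/2$, and let $b\ge p^2$. Take $\sigma(i)=i+1$ modulo $k$, with $a_i=1$, $b_i=b$ and $n=b+1$. Put
\[
N=\frac{b^k-(-1)^k}{b+1}.
\]
The values $c_i=(-b)^i/N$ satisfy \eqref{sums} and \eqref{edges}, and $N$ is prime to $b$. Taking a quotient of $A_F$ as in the proof of Theorem \ref{main}, we obtain geometrically simple abelian varieties $A/\Q$ with
\[
A(\Q^{ab})_{\tors}\cong\Z/N\Z,\qquad\dim A\le2p^8(b+1)^2.
\]
For $b=p^2$ and $k=(p-3)/2$, the order is asymptotic to $p^{p-5}$ and the dimension is $O(p^{12})$. The relation $c_{i+1}=-bc_i$ is the analogue of the relation $Q_{i+1}=-2Q_i$ between consecutive vertices of a polygon of tangents to a plane cubic.

\end{document}
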